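# Direct images of wild twistor D-modules under Kähler morphisms

Claude

*Autonomous unpublished manuscript*

**Abstract.** Mochizuki proved that pure and mixed twistor D-modules with arbitrary irregular singularities are stable under projective direct images. He later treated Kähler morphisms for regular pure modules. We remove the regularity assumption. Purity, hard Lefschetz and the Hodge–Riemann relations hold for all polarized pure twistor D-modules under proper Kähler morphisms, and mixed twistor D-modules are stable under these morphisms.

## 1. Introduction

Twistor D-modules are always the wild ones of [Mo11, Mo15]. No regularity is assumed.

Let $f:X\to Y$ be a holomorphic map of complex manifolds. Let $(\mathcal T,S)$ be a polarized pure twistor D-module of weight $w$ on $X$ whose support is proper over $Y$. A closed real $(1,1)$-form $\omega$ defines Lefschetz operators $L_\omega:f^j_\dagger\mathcal T\to f^{j+2}_\dagger\mathcal T(1)$. We call $(f,\mathcal T,\omega)$ **Lefschetz** if:

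1. each $f^j_\dagger\mathcal T$ is a pure twistor D-module of weight $w+j$;
2. $L_\omega^j:f_\dagger^{-j}\mathcal T\to f_\dagger^{j}\mathcal T(j)$ is an isomorphism for $j\ge0$;
3. $f_\dagger S\circ L_\omega^j$ polarizes $\ker L_\omega^{j+1}\subset f_\dagger^{-j}\mathcal T$.

### Previously known results

The strongest results I know of are the following two.

* **Projective morphisms, arbitrary singularities.** The triple is Lefschetz when $f$ is projective and $\omega$ represents a relatively ample line bundle. This is Mochizuki's theorem [Mo11, Ch. 18], which builds on [Sai88, Sab05, Mo07]. It yields the direct image theorem of *Mixed twistor D-modules*: mixed twistor D-modules are stable under projective direct images [Mo15, Prop. 7.2.7].
* **Kähler morphisms, regular singularities.** The triple is Lefschetz when $\omega$ is Kähler and $\mathcal T$ is regular [Mo22]. Other proofs exist for the constant Hodge module [Sai22] and for Hodge modules with an integral structure [Vi24].

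### New results

Call $\omega$ **$f$-Kähler along** a closed set $Z$ if each fibre $Z\cap f^{-1}(y)$ has a neighbourhood on which $\omega+i\partial\bar\partial\varphi$ is positive for some smooth real $\varphi$. This includes Kähler forms, relative Kähler forms, and Chern forms of relatively ample line bundles.

**Theorem A.** *Let $\mathcal T$ be a polarized pure twistor D-module whose support is proper over $Y$. If $\omega$ is $f$-Kähler along the support, then $(f,\mathcal T,\omega)$ is Lefschetz.*

**Theorem B.** *Let $\mathcal T$ be a mixed twistor D-module whose support is proper over $Y$, and suppose that some form is $f$-Kähler along the support. Then the $f_\dagger^j\mathcal T$ are mixed twistor D-modules, and the weight spectral sequence degenerates at $E_2$.*

**Corollary C.** *Let $\mathcal T$ be polarizable and pure, with underlying D-module $M$. Assume either the hypotheses of Theorem A, or that $X$ is compact and bimeromorphic to a Kähler manifold. Then the $f_\dagger^j\mathcal T$ are polarizable and pure, and $f_+M\simeq\bigoplus_j\mathcal H^j(f_+M)[-j]$.*

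### Method and credits

The proof is an induction on the dimension of the support. It has three new ingredients.

* **An injection into harmonic forms (§4).** We embed the de Rham cohomology of the minimal extension of a good wild harmonic bundle into the $L^2$ harmonic forms. This gives hard Lefschetz in every dimension. We neither need nor prove an $L^2$ Poincaré lemma.
* **A fibration (§5).** An irregular singularity forces, after an alteration, a non-trivial fibration. This gives purity and positivity.
* **A descent (§6).** A short argument descends the theorem along the alteration.

Replacing Lefschetz pencils by a fibration built from the coefficients, and using analysis only for hard Lefschetz, is the strategy of Villadsen [Vi24], who uses period maps. Holomorphic subcomplexes of $L^2$ complexes go back to Zucker and Kashiwara–Kawai, and our lattices are modelled on Deligne's good lattices. Section 6 does the job of [Mo22, §6.3] and develops the restriction argument of [Sai22, §2]. The deformation of polarizations follows de Cataldo and Migliorini.

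## 2. Tools from the theory of twistor D-modules

We omit Tate twists and use the sign conventions of [Sab05]. Those of [Mo15, Mo22] are equivalent. The operator $L_\omega$ is induced by the wedge product and depends only on $\omega$ modulo $i\partial\bar\partial$-exact forms. We write it simply as $\omega$.

The direct image to a point is $H(X,\mathcal T)=\bigoplus_jH^j(X,\mathcal T)$. We call it *pure* if each $H^j$ is pure of weight $w+j$.

**(T1) Structure** [Mo11, Chs. 17, 19], [Mo15, §15.2]. Polarizable pure modules of a given weight form a semisimple abelian category that is closed under direct summands. There are no non-zero morphisms to a lower weight, and Kashiwara's equivalence holds. A polarized module is the orthogonal sum of its strict support components. Polarized modules with strict support $Z$ are equivalent to generically defined wild harmonic bundles on $Z$. If $Z$ is compact, such a bundle becomes good on a projective modification of $Z$.

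**(T2) The projective case** of Theorem A holds [Mo11, Ch. 18].

**(T3) The tame case** [Mo22, Thm. 1.6]. Theorem A holds when $Y$ is a point, $X$ is compact Kähler, and $\mathcal T$ comes from a tame harmonic bundle on the complement of a simple normal crossing divisor.

**(T4) Composition** [Sab05, §§1.6, 6.4]. There is a Leray spectral sequence of $\mathcal R$-triples $g^i_\dagger f^j_\dagger\mathcal T\Rightarrow(gf)_\dagger^{i+j}\mathcal T$, compatible with Hermitian dualities and Lefschetz operators. Suppose $(f,\mathcal T,\eta)$ is Lefschetz. Deligne's arguments [De94], which apply in any abelian category, show that the sequence degenerates and that its filtration $P$ splits:
$$(gf)_\dagger^m\mathcal T\simeq\bigoplus_{i+j=m}g_\dagger^if_\dagger^j\mathcal T.\tag{2.1}$$
Here $\mathrm{Gr}^P_j=g_\dagger f^j_\dagger\mathcal T$ and $P_j^\perp=P_{-j-1}$. The duality induced on $\mathrm{Gr}^P$ is $g_\dagger f_\dagger S$.

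Write $\mathrm A_{<n}$ for Theorem A restricted to supports of dimension less than $n$.

**Proposition 2.1 (Saito's inductive step).** *Assume $\mathrm A_{<n}$. Then Theorem A holds when $\mathcal T$ has strict support $Z$ with $\dim Z=n$ and $\dim f(Z)>0$.*

This is the inductive step of [Sai88, Prop. 5.3.4], [Sab05, §6.3] and [Mo11, Ch. 18]. Ampleness enters it only through the induction hypothesis, as is also exploited in [Sai22, Mo22, Vi24]. We recall the argument to make this visible.

*Proof.* Let $t$ be a local holomorphic function on $Y$. After a graph embedding it is a coordinate. Local components on which $t\circ f$ vanishes contribute direct images from $\{t=0\}$, for which there is nothing to check along $t$. So assume there are none.

Let $\Psi$ be the vanishing cycle functor or a nearby cycle functor with ramified exponential twist. Let $W$ be the monodromy filtration. The primitive parts of $\mathrm{Gr}^W\Psi\mathcal T$ are polarized and have support of dimension less than $n$. By $\mathrm A_{<n}$, the term $E_1=f_\dagger\mathrm{Gr}^W\Psi\mathcal T$ of the spectral sequence of $W$ is a polarized bigraded Lefschetz twistor module. So is $E_2$, by Saito's lemma on the cohomology of such modules [Sab05, §4.2]. The later differentials vanish for weight reasons. Therefore:

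$(*)$ $f^j_\dagger\Psi\mathcal T$ is strict, $W$ induces its monodromy filtration, and the graded object is polarized bigraded Lefschetz.

For any proper map, this strictness implies that $f^j_\dagger\mathcal T$ is strictly specializable along $t$, with all twists, and that $\Psi f_\dagger^j\mathcal T=f^j_\dagger\Psi\mathcal T$ [Sab05, Ch. 3], [Sab09, §2.4], [Mo11, Ch. 22]. The polarizations in $(*)$ give the decomposition $\operatorname{im}(\mathrm{can})\oplus\ker(\mathrm{var})$ of the vanishing cycles [Sab05, §4.2]. This is strict S-decomposability along $t$.

Since $\dim f(Z)>0$, every $y\in f(Z)$ lies on such a hypersurface $\{t=0\}$. Strictness and hard Lefschetz near $y$ follow from the same properties of the nearby and vanishing cycles. A component supported at $y$ is a summand of the graded vanishing cycles, so $(*)$ gives its purity and polarization. For the other components, $(*)$ is the inductive definition of purity and polarization. ∎

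## 3. Linear algebra

Pure twistor structures of a fixed weight are equivalent to vector spaces [Sab05, §2.1]. Under this equivalence a pure $H(X,\mathcal T)$ becomes a graded vector space $A$. It carries a non-degenerate $(-1)^j$-Hermitian pairing $S$ between $A^j$ and $A^{-j}$. Lefschetz operators become commuting skew-adjoint operators of degree 2.

We say that $L$ **polarizes** $A$ if, for all $k\ge0$, the map $L^k:A^{-k}\to A^k$ is bijective and $S(L^kx,x)>0$ for $0\ne x\in A^{-k}\cap\ker L^{k+1}$. These are conditions 2 and 3 of §1.

Let $\ell,\eta$ be two such operators. Let $P$ be an increasing filtration by graded subspaces with $P_j^\perp=P_{-j-1}$, $\ell P_j\subset P_j$ and $\eta P_j\subset P_{j+2}$. Put $G^{i,j}=\mathrm{Gr}^P_jA^{i+j}$. We say that $(P,\ell,\eta)$ is **bipolarized** if $\ell$ and $\eta$ satisfy hard Lefschetz in the first and second index respectively, and
$$S(\ell^i\eta^jx,x)>0\quad\text{for }0\neq x\in G^{-i,-j}\cap\ker\ell^{i+1}\cap\ker\eta^{j+1}.$$
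Such elements $x$ are called *biprimitive*.

For a nilpotent operator $N$ on a space $H$, let $W(N|H)$ be its weight filtration centred at $0$. It is preserved by all maps commuting with $N$. Put
$$P^\ell_jA^m=W_{j-m}(\ell|A)\cap A^m.$$
This is the unique $\ell$-stable graded filtration for which $\ell$ satisfies hard Lefschetz in the first index. It is self-dual. A map of degree $d$ commuting with $\ell$ sends $P_j^\ell$ to $P^\ell_{j+d}$.

**Lemma 3.1.**

(a) *In a connected continuous family of operators satisfying hard Lefschetz, if one polarizes $A$, then all do.*

(b) *If $(P,\ell,\eta)$ is bipolarized, then $\ell+\varepsilon\eta$ polarizes $A$ for small $\varepsilon>0$.*

(c) *If $\ell+\varepsilon\eta$ polarizes $A$ for all small $\varepsilon>0$, then $(P^\ell,\ell,\eta)$ is bipolarized.*

*Proof.* (a) The primitive subspaces vary continuously, and the Hermitian forms on them are non-degenerate.

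(b) The operator $\ell+\eta$ polarizes $G$ with its total grading [Sab05, §2.1]. Split $P$ and rescale $\mathrm{Gr}^P_j$ by $\varepsilon^{-j/2}$. As $\varepsilon\to0$, the rescaled pair $(S,\ell+\varepsilon\eta)$ tends to the pair $(S,\ell+\eta)$ on $G$. Being a polarization is an open condition.

(c) This is the relative monodromy theorem [CK82, Thm. 3.3], [CKS86, Prop. 4.72] for the cone spanned by $\ell$ and $\ell+\varepsilon_0\eta$. See [Mo15, §8.2] for the twistor form and [AHL25] for a direct treatment. ∎

**Lemma 3.2.** *Suppose $\ell+\varepsilon\eta$ polarizes both $A$ and $B$ for small $\varepsilon>0$. Let $\rho:A\to B$ have degree one, commute with $\ell$ and $\eta$, and satisfy*
$$S_A(\eta x,y)=-S_B(\rho x,\rho y).$$
*Then $\rho:\mathrm{Gr}^{P^\ell}_jA\to\mathrm{Gr}^{P^\ell}_{j+1}B$ is injective for $j\ge1$.*

*Proof.* Both spaces are bipolarized by Lemma 3.1(c). The sum of the kernels for $j\ge1$ is stable under $\ell$ and $\eta$. If it is non-zero, it contains a non-zero bihomogeneous element killed by both. This element is $\ell^i\eta^jx$ with $x\in G_A^{-i,-j}$ biprimitive and $j\ge1$.

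Put $b=\rho x\in G_B^{-i,-(j-1)}$. Then $\ell^{i+1}b=0$ and $\ell^i\eta^jb=0$. Hard Lefschetz for $\ell$ gives $\eta^jb=0$, so $b$ is biprimitive. Hence
$$0<S_A(\ell^i\eta^jx,x)=-S_B(\ell^i\eta^{j-1}b,b)\le0,$$
a contradiction. ∎

## 4. Hard Lefschetz for good wild harmonic bundles

In this section $(X,\omega)$ is a compact Kähler manifold of dimension $n$. Let $D=\bigcup_{i\in\Lambda}D_i$ be a simple normal crossing divisor, and put $D_K=\bigcap_{i\in K}D_i$. Let $(E,\theta,h)$ be an unramifiedly good wild harmonic bundle on $U=X\setminus D$.

Fix a generic $\lambda$ with $|\lambda|=1$, and let $\nabla$ be the flat connection of $(E,\lambda^{-1}\theta,h)$. Let $V=\mathcal{PE}^\lambda$ be the meromorphic connection formed by the holomorphic sections of moderate growth. Let $V_0=\mathcal P_0\mathcal E^\lambda$ be its lattice of sections of norm $O(\prod|z_i|^{-\varepsilon})$ for all $\varepsilon>0$. Let $M=\operatorname{im}(V(!D)\to V)$ be the minimal extension. We shift de Rham complexes so that $\mathrm{DR}$ is perverse.

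**Theorem 4.1.** *The map $\omega^k:H^{-k}(X,\mathrm{DR}\,M)\to H^k(X,\mathrm{DR}\,M)$ is injective for all $k\ge0$.*

### 4.1 A lemma on nilpotent orbits

Say that commuting nilpotent operators $(N_i)_{i\in K}$ on $H$ are *of Hodge type* if they underlie a nilpotent orbit of polarized complex Hodge structures. Write $N_I=\sum_{i\in I}N_i$ and $N^J=\prod_{j\in J}N_j$. The partial Koszul complex is
$$\Pi(H)=\bigoplus_{J\subset K}N^JH\,e_J\subset H\otimes\textstyle\bigwedge\mathbb C^K,\qquad d=\sum N_i\,e_i\wedge.$$
We use the following facts from [CKS87, (1.13), (1.16)] and [KK87].

* Hodge type is preserved by forgetting some of the $N_i$, and by replacing $H$ with $N_kH$. For $k\in I$,
$$W_m(N_I|N_kH)=N_kW_{m+1}(N_I|H)=N_kH\cap W_{m-1}(N_I|H).\tag{4.1}$$
* Deligne's splitting is a grading of $H$ that splits $W(N_K|H)$ and in which each $N_i$ has degree $-2$. Give the degree $d$ part of $N^JH\,e_J$ the *weight* $d+2|J|$. The purity theorem says that $H^p(\Pi(H))$ has weights at most $p$.

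For a chain $c$ of non-empty sets, define
$$\Pi_c(H)=\bigoplus_{J\subset K}\Big(\bigcap_{I\in c,\ I\subset K}W_{|I\setminus J|-1}(N_I|N^JH)\Big)e_J\ \subset\ \Pi(H).$$
By (4.1) and the functoriality of $W$, this is a subcomplex. For the same reasons it is stable under contractions and under operators commuting with the $N_i$. Iterating (4.1) shows that, for $I\in c$ with $I\subset K$, its $e_J$-component lies in
$$W_{|I|-2|I\cap J|-1}(N_I|H).\tag{4.2}$$

**Lemma 4.2.** *The inclusion $\Pi_c(H)\subset\Pi(H)$ is a quasi-isomorphism.*

*Proof.* Discard the members of $c$ that are not contained in $K$, and use induction on the length of $c$. Let $I$ be the largest member, and filter by $|J\setminus I|$. The graded pieces are the same complexes for the spaces $N^{J'}H$, $J'\subset K\setminus I$, with the operators $(N_i)_{i\in I}$. So we may assume $I=K$.

Put $c'=c\setminus\{K\}$. Then $\Pi_{c'}$ is graded by weight, and $\Pi_c$ is its part of weight at most $|K|-1$. By induction $\Pi_{c'}$ has the cohomology of $\Pi$. This cohomology vanishes in degree $|K|$, because the last differential is onto. By purity it therefore has weights at most $|K|-1$. ∎

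### 4.2 Asymptotics

Let $s_i$ be the canonical section of $\mathcal O(D_i)$. Choose metrics such that $y_i=-\log|s_i|^2\ge2$. For small $\varepsilon>0$, the form
$$\omega_P=\omega-\varepsilon\sum_i dd^c\log y_i$$
is a complete Kähler metric of Poincaré type on $U$. Smooth forms on $X$, and the forms $d\log y_i$ and $d^c\log y_i$, are bounded for it. All $L^2$ conditions refer to $h$ and $\omega_P$.

Near $x\in D$, take coordinates with $D=\{z_1\cdots z_r=0\}$. Put $e_i=dz_i/z_i$ and $[j]=\{1,\dots,j\}$. Put $t_j=y_j/y_{j+1}$ for $j<r$, and $t_r=y_r$.

A KMS value $(b,\alpha)\in\mathbb R\times\mathbb C$ gives the parabolic weight $b+2\operatorname{Re}(\lambda\bar\alpha)$ and the residue eigenvalue $-b+2i\operatorname{Im}(\bar\lambda\alpha)$. So for generic $\lambda$ the lattice $V_0$ is non-resonant. The eigenvalue $0$ corresponds to the weight $0$. The other eigenvalues are non-integral and have weights in $(-1,0)$. With this choice, Mochizuki's results read as follows.

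**(W1) Formal structure** [Mo11, §§2.4.2, 7.4, 8.2]. The completion of $V_0$ at $x$ is
$$\bigoplus_a\widehat{\mathcal O}\otimes R_a,\qquad\nabla=d+da+\sum_{i\le r}A_ie_i.$$
Each $a$ is either $0$ or a unit times $z^{-m(a)}$ with $0\ne m(a)\in\mathbb N^r$. The $A_i$ are commuting endomorphisms of $R_a$ with no non-zero integer eigenvalue. For $K\subset[r]$, group the summands according to whether $a$ has a pole along some $D_i$ with $i\in K$. This coarser decomposition exists on the completion along $D_K$.

**(W2) Limit structure** [Mo11, §11.2], [Mo07, Chs. 3, 12]. On each joint generalized eigenspace in $R_a$, the nilpotent parts $N_i$ of the $A_i$ form a fibre of a polarized mixed twistor structure. They are therefore of Hodge type: such a fibre is functorially isomorphic to the fibre of the associated split structure, which is a nilpotent orbit.

**(W3) Norm estimate** [Mo11, §11.7]. For any numbering of the branches at $x$, there is a holomorphic frame $(v)$ of $V_0$, with parabolic weights $b_i(v)\in(-1,0]$ and integers $k_j(v)$, having the following properties.

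* On $D_{[j]}$, the vectors with $b_1(v)=\dots=b_j(v)=0$ give a frame of the joint parabolic quotient of weight zero. The other vectors map to zero there.
* This frame is adapted to $W(N_{[j]})$, and $v$ has weight $k_j(v)$.
* Where all $t_j\ge1/2$, we have $|v|_h^2\le C\prod_i|z_i|^{-2b_i(v)}\prod_jt_j^{k_j(v)}$.

**(W4) Rapid decay** [Mo14, §§3.2, 5.1]. Let $\mathcal A^\bullet$ be the smooth forms on $X$, and $\mathcal A^\bullet_{\rm rd}$ those vanishing to infinite order on $D$.

* The map $V\otimes\mathcal A^\bullet_{\rm rd}=V(!D)\otimes\mathcal A_{\rm rd}^\bullet\to V(!D)\otimes\mathcal A^\bullet$ is a quasi-isomorphism.
* The wedge product identifies $\mathrm{DR}\,V$ with the Verdier dual of $V^\vee\otimes\mathcal A_{\rm rd}^\bullet[n]$.
* The map $\mathrm{DR}\,V(!D)\to\mathrm{DR}\,V$ is the direct image, from the real blow-up, of the inclusion of the rapidly decaying flat sections in the moderate ones.

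### 4.3 Holomorphic subcomplexes

For $x\in D$, let $K(x)=\{i:x\in D_i\}$. Let $H_x\subset V_0|_x$ be the joint generalized kernel of the $A_i$ in $R_0$. Let $\mathrm{pr}_x$ be the projection to $H_x$ along the other summands and eigenspaces. For a chain $c$ of non-empty subsets of $\Lambda$, put
$$\Pi_c(x)=\Pi_c(H_x)\otimes\textstyle\bigwedge T_x^*D_{K(x)}\ \subset\ H_x\otimes\Omega^\bullet(\log D)|_x.$$
Changing the equations $z_i$ adds elements of $T^*_xD_{K(x)}$ to the $e_i$. Since $\Pi_c(H_x)$ is stable under contractions, $\Pi_c(x)$ does not depend on the coordinates.

Define $V_{-k-1}=\{s\in V_{-k}:\nabla s\in V_{-k}\otimes\Omega^1(\log D)\}$ for $k\ge0$. This is the kernel of an $\mathcal O$-linear map. Hence $V_{-k}$ is coherent, with completion $\bigoplus_az^{km(a)}\widehat{\mathcal O}\otimes R_a$, where $m(0)=0$. Set
$$\mathcal F_c^p=\{s\in V_{p-n-1}\otimes\Omega^p(\log D):\ \mathrm{pr}_xs(x)\in\Pi_c(x)\text{ for all }x\in D\}.$$

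**Proposition 4.3.** *$\mathcal F_c$ is a subcomplex of $\Omega^\bullet\otimes M$, and the inclusion is a quasi-isomorphism.*

*Proof.* A complex $\mathcal F$ of $\mathcal O$-modules whose differentials are differential operators induces a complex $\mathcal F\otimes_{\mathcal O}\mathcal D$ of right $\mathcal D$-modules. Applying $\otimes^L_{\mathcal D}\mathcal O$ recovers $\mathcal F$ [Sai89]. We prove three assertions:

1. $\mathcal D\cdot V_0(-kD)$ is independent of $k\ge0$;
2. $\mathcal F_c$ is a subcomplex of $\Omega^\bullet\otimes\mathcal DV_0$;
3. the inclusion becomes a quasi-isomorphism after applying $\otimes_{\mathcal O}\mathcal D$.

The first gives $M=\mathcal DV_0$. Indeed, $M$ is the smallest coherent submodule agreeing with $V$ on $U$, and it contains $V_0(-kD)$ for large $k$. So the three assertions imply the proposition.

*Step 1: reduction to models.* By (W1), the spaces $H_y$ at the points with $K(y)=K$ are the fibres of a holomorphic direct summand $H_K$ of $V_0|_{D_K}$. It carries holomorphic endomorphisms $N_i$, $i\in K$. At any $x\in D_K$, its completion is a sum of eigenspaces in the decomposition (W1), and the $N_i$ are constant there.

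Kernels, images, sums and intersections commute with completion. So the $\Pi_c(y)$ extend to a subbundle of $H_K\otimes\Omega^\bullet(\log D)$ over all of $D_K$. Thus $\mathcal F_c^p$ is the kernel of an $\mathcal O$-linear map to a sum of vector bundles on the $D_K$. It is coherent, and its formation commutes with completion.

By faithful flatness, all three assertions can be checked after completion. We may therefore assume that
$$V_0=\mathcal O\otimes R,\qquad\nabla=\nabla_0+da,\qquad\nabla_0=d+\sum A_ie_i$$
on a polydisc, and that each $A_i$ has a single eigenvalue.

*Step 2: the case $a=0$.* Put $e_j=dz_j/z_j$ and $A_j=0$ also for $j>r$. For an integer $\mu\neq0$, the operator $\mu+A_j$ is invertible. The formula $\partial_j(z^\mu v)=(\mu_j+A_j)z^\mu v/z_j$ proves assertion 1. It also shows that $M$ consists of the meromorphic series $\sum z^\mu v_\mu$ with $v_\mu\in\big(\prod_{\mu_j<0}A_j\big)R$.

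Write a form as $\sum z^\mu v_{\mu,J}\,e_J$. It lies in $\Omega^\bullet\otimes M$ exactly when
$$v_{\mu,J}\in\Big(\prod_{\mu_j<0}A_j\prod_{j\in J,\ \mu_j=0}A_j\Big)R.$$
It lies in $\mathcal F_c$ exactly when it is logarithmic and, for each $\mu$, the coefficient of $z^\mu$ lies in $\Pi_c(R)\otimes\bigwedge(e_j:j\notin K)$. Here $\Pi_c(R)$ is formed with
$$K=\{i\le r:\mu_i=0,\ A_i\text{ nilpotent}\}.$$
The conditions for smaller $K$ follow from this one by the functoriality of $W$. These descriptions prove assertion 2.

Both complexes are stable under $A_j$ and under contraction $\iota_j$ with $z_j\partial_j$. The operator $\nabla\iota_j+\iota_j\nabla$ acts on the $z^\mu$ terms as $\mu_j+A_j$. For $\mu_j\neq0$ its inverse is bounded independently of $\mu$. So the terms with $\mu\ne0$ form acyclic summands of both stalks at the origin.

If some $A_j$ is invertible, the constant terms are acyclic too. Otherwise they form $\Pi_c(R)\subset\Pi(R)$, and Lemma 4.2 applies. At every other point we have a model of the same kind. So $\mathcal F_c\to\Omega^\bullet\otimes M$ is a quasi-isomorphism.

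Next, filter $\mathcal F_c\otimes\mathcal D$ by order. The graded complex is $\mathcal F_c\otimes\mathcal O[\xi_1,\dots,\xi_n]$, with differential $\sum\xi_j\,dz_j\wedge$. On it, $\iota_j$ is a homotopy between $0$ and multiplication by $z_j\xi_j$. The set $\{z_1\xi_1=\dots=z_n\xi_n=0\}$ has dimension $n$, so $\mathcal F_c\otimes\mathcal D$ has holonomic cohomology. The cone of the map in assertion 3 is therefore holonomic and has zero de Rham complex. Hence it is zero.

*Step 3: the case $a\ne0$.* Put $m=m(a)$. Let $\mathcal F^{\rm reg}_c$ and $M^{\rm reg}$ be the objects of Step 2 for $\nabla_0$, and let $\mathcal E^a=(\mathcal O[z^{-m}],d+da)$. Choose $i$ with $m_i>0$. Then $z^m\cdot z_i\partial_ia$ is a unit.

Applying $z_i\partial_i$ repeatedly shows that $\mathcal D\cdot V_0(-kD)$ contains $V_0(-kD)[z^{-m}]$. It therefore equals $M^{\rm reg}\otimes\mathcal E^a$. This proves assertion 1.

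Let $\mathcal G\subset R\otimes\Omega^\bullet(\log D)$ be defined by the conditions along those $D_K$ on which $z^m$ does not vanish identically. Then
$$\mathcal F_c^p=z^{(n+1-p)m}\mathcal G^p.$$
The sheaf $\mathcal G$ is stable under $\nabla_0$ and under logarithmic contractions. It is also stable under the wedge product with logarithmic 1-forms whose poles lie in $\{z^m=0\}$, such as $z^mda$. So the $z^{-km}\mathcal F_c$, $k\ge0$, are complexes. Their union is $\mathcal F_c^{\rm reg}\otimes\mathcal E^a$. This proves assertion 2.

On $z^{-(k+1)m}\mathcal F_c/z^{-km}\mathcal F_c$ the differential is $da\wedge$. Contraction with $(z_i\partial_ia)^{-1}z_i\partial_i$ is an $\mathcal O$-linear contracting homotopy of this quotient. Hence $\mathcal F_c\otimes\mathcal D$ is quasi-isomorphic to
$$(\mathcal F_c^{\rm reg}\otimes\mathcal E^a)\otimes\mathcal D\simeq(\mathcal F_c^{\rm reg}\otimes\mathcal D)\otimes\mathcal E^a.$$
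Since $\mathcal E^a$ is $\mathcal O$-flat, assertion 3 follows from Step 2. ∎

### 4.4 A map to $L^2$ forms

For a total order $\sigma$ on $\Lambda$, put
$$U_\sigma=\{x\in U:\ y_i(x)>y_j(x)/2\text{ whenever }i<_\sigma j\}.$$
For a non-empty set $\mathfrak s$ of orders, let $U_{\mathfrak s}=\bigcap_{\sigma\in\mathfrak s}U_\sigma$. Let $c(\mathfrak s)$ be the chain of non-empty sets that are initial segments of every $\sigma\in\mathfrak s$.

**Lemma 4.4.** *A section of $\mathcal F_{c(\mathfrak s)}$ near $x\in D$ is square integrable on the part of $U_{\mathfrak s}$ near $x$.*

*Proof.* If $K(x)\notin c(\mathfrak s)$, then $U_{\mathfrak s}$ misses a neighbourhood of $x$. So assume $K(x)\in c(\mathfrak s)$, and number $K(x)=[r]$ according to one order in $\mathfrak s$. Then all $t_j>1/2$ on $U_{\mathfrak s}$.

Suppose $[j]\notin c(\mathfrak s)$. Then another order in $\mathfrak s$ puts some $k$ with $j<k\le r$ before some $i\le j$. This gives $y_j<2y_i<4y_k<8y_{j+1}$, so $t_j$ is bounded.

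Expand the section $s$ in the frame of (W3). Consider one term $g\,v\,e_J\wedge dz_{J'}$ with $J\subset[r]$ and $J'\cap[r]=\emptyset$. Put
$$\nu_j=k_j(v)+2|J\cap[j]|-j.$$
We have $|e_i|\asymp y_i$. The radial part of the volume form is $\prod dy_i/y_i^2$, and $y_i=t_i\cdots t_r$. So the squared norm of the term is bounded by a constant times the integral of
$$|g|^2\prod_i|z_i|^{-2b_i(v)}\prod_jt_j^{\nu_j}\frac{dt_j}{t_j}\tag{4.3}$$
over the $t_j$ and over bounded angular and tangential variables.

Let $q$ be the least index such that either $b_q(v)<0$, or $[q]\in c(\mathfrak s)$ and $\nu_q\ge0$. If there is none, put $q=r+1$. For $j<q$, either $t_j$ is bounded or $\nu_j<0$. So these variables cause no divergence.

Suppose $q\le r$ and $b_q(v)=0$. Then $b_1(v)=\dots=b_q(v)=0$. At a general point $y\in D_{[q]}$, the components of $s(y)$ with $a\ne0$ vanish, because $s$ has coefficients in $V_{-1}$. So $s(y)$ and $\mathrm{pr}_ys(y)$ have the same image in the parabolic quotient of weight zero. By (4.2) and $\nu_q\ge0$, the coefficient $g$ vanishes at $y$. Hence $g\in(z_1,\dots,z_q)$.

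Thus, whenever $q\le r$, the factor $|g|^2\prod|z_i|^{-2b_i(v)}$ is $O(e^{-\delta y_q})$ for some $\delta>0$. Since $y_q=t_q\cdots t_r$, the integral (4.3) converges in the remaining variables. ∎

We now glue these complexes. Take a smooth function $\chi\ge0$ with $\chi=0$ on $(-\infty,-1/2]$ and $\chi=1$ on $[0,\infty)$. The functions $\prod_{i<_\sigma j}\chi(\log y_i-\log y_j)$ have sum at least 1. Normalizing them gives a partition of unity $(\chi_\sigma)$ subordinate to $(U_\sigma)$, with all $d\chi_\sigma$ bounded.

Let $\Sigma$ be the simplex whose vertices are the orders. To a face $\mathfrak s=(\sigma_0,\dots,\sigma_p)$ attach the Whitney form
$$w_{\mathfrak s}=p!\sum_k(-1)^k\chi_{\sigma_k}\,d\chi_{\sigma_0}\wedge\dots\wedge\widehat{d\chi_{\sigma_k}}\wedge\dots\wedge d\chi_{\sigma_p}.$$
It is bounded and supported in $U_{\mathfrak s}$. The map $\mathfrak s^*\mapsto w_{\mathfrak s}$ is a chain map from the simplicial cochains $C^\bullet(\Sigma)$ to forms on $U$, and it sends $1$ to $1$.

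Smooth functions are flat over $\mathcal O$, by Malgrange's theorem. So we may define
$$\mathcal C=\bigoplus_{\mathfrak s}\mathfrak s^*\otimes\big(\mathcal F_{c(\mathfrak s)}\otimes_{\mathcal O}\mathcal A^{0,\bullet}\big)\ \subset\ C^\bullet(\Sigma)\otimes(M\otimes\mathcal A^\bullet).$$
This is a subcomplex, because enlarging $\mathfrak s$ enlarges $\mathcal F_{c(\mathfrak s)}$. It is a module over $\mathcal A^\bullet$, so its terms are fine. Proposition 4.3, the Dolbeault lemma and the contractibility of $\Sigma$ give
$$\mathcal C[n]\simeq\mathrm{DR}\,M.$$

Define $\Phi(\mathfrak s^*\otimes u)=w_{\mathfrak s}\wedge u$. By Lemma 4.4, this is an $\mathcal A^\bullet$-linear chain map from $\mathcal C$ to smooth $E$-valued forms on $U$ that are locally $L^2$ on $X$.

Functions vanishing to infinite order on $D$ are divisible by every power of an equation of $D$. So $u\mapsto1\otimes u$ maps $V\otimes\mathcal A_{\rm rd}^\bullet$ into $\mathcal C$, and
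$$\Phi(1\otimes u)=u.\tag{4.4}$$

### 4.5 Proof of Theorem 4.1

Apply the same construction to the dual harmonic bundle. This gives $M'\subset V^\vee$, $\mathcal C'$ and $\Phi'$. The form $\langle\Phi u\wedge\Phi'u'\rangle$ and its differential are locally $L^1$. By Gaffney's Stokes theorem on the complete manifold $U$, this product is a chain map from $\mathcal C\otimes\mathcal C'$ to currents on $X$. It defines a morphism of perverse sheaves
$$\kappa:\mathrm{DR}\,M\to\mathbf D\,\mathrm{DR}\,M'.$$

We claim that $\kappa$ is an isomorphism. By (4.4) and (W4), the composite
$$\mathrm{DR}\,V(!D)\twoheadrightarrow\mathrm{DR}\,M\xrightarrow{\ \kappa\ }\mathbf D\,\mathrm{DR}\,M'\to\mathbf D\,\mathrm{DR}\,V^\vee(!D)\simeq\mathrm{DR}\,V$$
is the natural map, whose image is $\mathrm{DR}\,M$. So $\kappa$ is injective. By symmetry its transpose is injective, which proves the claim. By Verdier duality, the pairing
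$$(u,u')\mapsto\int_U\langle\Phi u\wedge\Phi'u'\rangle\tag{4.5}$$
is perfect on the cohomology of the global sections of $\mathcal C$ and $\mathcal C'$.

Let $\mathsf H$ be the orthogonal projection to $L^2$ harmonic forms. By completeness, $\mathsf H$ kills every $L^2$ form $\nabla\gamma$ with $\gamma\in L^2$. Also, a closed $L^2$ form killed by $\mathsf H$ is an $L^2$ limit of differentials of compactly supported forms. The Kähler identities for harmonic bundles [Si92, §2] show that $\mathsf H$ commutes with $\omega_P\wedge$.

Let $u$ be a closed global section of $\mathcal C^{n-k}$ such that $\omega^k\wedge u$ is exact. The form $\omega_P^k-\omega^k$ is the differential of a bounded form. Hence $\omega_P^k\wedge\Phi u$ has an $L^2$ primitive, and so $\omega_P^k\wedge\mathsf H\Phi u=0$.

The pointwise Lefschetz theorem gives $\mathsf H\Phi u=0$. Then (4.5) vanishes for every closed $u'$, so the class of $u$ is zero. ∎

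**Corollary 4.5.** *Let $\mathcal T$ be the pure twistor D-module of $(E,\theta,h)$. If $H(X,\mathcal T)$ is pure, then every Kähler form satisfies hard Lefschetz on it.*

*Proof.* The underlying $\mathcal R$-module is the image of $\mathcal{QE}[!D]\to\mathcal{QE}[*D]$. This map has strict cokernel and specializes at generic $\lambda$ to the corresponding map of D-modules [Mo15, Chs. 3, 5, 10]. So the module specializes to the minimal extension of $\mathcal{QE}^\lambda$.

The connection $\mathcal{QE}^\lambda$ is obtained from $V$ by multiplying the irregular values by a positive constant and keeping the Stokes filtrations [Mo11, §11.1]. By the last item of (W4), the two minimal extensions have isomorphic de Rham complexes.

Purity implies that the cohomology is locally free in $\lambda$. Its fibre at $\lambda$ is therefore $H^j(X,\mathrm{DR}\,M)$, and $L_\omega$ acts there as a non-zero multiple of the cup product. By Theorem 4.1, $L_\omega^k$ is injective on this fibre. It is a morphism of pure twistor structures of the same weight, and they have the same rank by duality. So it is an isomorphism. ∎

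## 5. Irregular singularities force a fibration

**Lemma 5.1.** *Let $X$ be a connected compact Kähler $n$-fold. Let $(E,\theta,h)$ be a good wild harmonic bundle on $(X,D)$ whose Higgs eigenvalues are single-valued meromorphic 1-forms. Then it is unramifiedly good. If it is not tame, then either $X$ has a non-constant meromorphic function, or the Albanese image of $X$ has dimension strictly between $0$ and $n$.*

*Proof.* On a local ramified cover, each eigenvalue is $da$ plus a logarithmic form, where $a$ is an irregular value. A meromorphic function with logarithmic differential is holomorphic. So the eigenvalue determines $a$ modulo holomorphic functions.

It follows that the irregular values are unramified. It also follows that, for each eigenvalue, they glue to a global section of $\mathcal O(*D)/\mathcal O$. If the bundle is not tame, this section is non-zero for some eigenvalue $\theta_1$.

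Assume that all meromorphic functions on $X$ are constant. Then the section does not lift to $H^0(X,\mathcal O(*D))$. So $H^1(X,\mathcal O)\ne0$, and the Albanese map is non-constant.

Suppose the Albanese image had dimension $n$. Then $X$ would carry $n$ generically independent holomorphic 1-forms. The form $\theta_1$ would be a combination of them with meromorphic, hence constant, coefficients. This is impossible, since $\theta_1$ has a pole. ∎

**Proposition 5.2.** *Assume $\mathrm A_{<n}$. Let $X$ and $(E,\theta,h)$ be as in Lemma 5.1, with associated polarized module $\mathcal T$. If $X$ has a non-constant meromorphic function, assume that it has a non-constant holomorphic map to $\mathbb P^1$. Then $(X\to\mathrm{pt},\mathcal T,\omega)$ is Lefschetz for every Kähler form $\omega$.*

*Proof.* If $n=1$, the class of $\omega$ is a positive multiple of an ample class, and (T2) applies. If the bundle is tame, (T3) applies. Otherwise Lemma 5.1 gives a holomorphic map $g$ to a compact Kähler manifold with $0<\dim g(X)<n$. Let $\ell$ be the pull-back of a Kähler form by $g$.

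By Proposition 2.1, $(g,\mathcal T,\omega)$ is Lefschetz. Apply $\mathrm A_{<n}$ to the primitive parts of the $g_\dagger^j\mathcal T$, and use (T4). This shows that $H(X,\mathcal T)$ is pure and that $(P,\ell,\omega)$ is bipolarized. By Lemma 3.1(b), some Kähler form $\ell+\varepsilon\omega$ polarizes $H(X,\mathcal T)$.

By Corollary 4.5, every form on the segment from $\ell+\varepsilon\omega$ to $\omega$ satisfies hard Lefschetz. Lemma 3.1(a) finishes the proof. ∎

## 6. Descent along an alteration

In this section we assume $\mathrm A_{<n}$ and fix the following data.

* $X$ is a complex manifold with a Kähler form $\ell$.
* $\widetilde Z$ is a connected compact Kähler $n$-fold, and $\pi:\widetilde Z\to X$ is generically finite onto its image $Z$.
* $\Gamma$ is an effective divisor on $\widetilde Z$ such that $\mathcal O(-\Gamma)$ is $\pi$-ample.
* $\widetilde{\mathcal T}$ is a polarized module with strict support $\widetilde Z$. Its cohomology $A=H(\widetilde Z,\widetilde{\mathcal T})$ is pure and is polarized by every Kähler form.

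We write $\ell$ also for $\pi^*\ell$, and $\gamma$ for the Chern class of $\mathcal O(\Gamma)$. We write $P$ for the Leray filtrations of $\pi$.

**Lemma 6.1.** *There is a polarized pure module $\mathcal T_\Gamma$ on $\widetilde Z$, with support of dimension less than $n$, and a map $\rho:A\to B=H(\widetilde Z,\mathcal T_\Gamma)$ of degree one. The map commutes with $\ell$ and $\gamma$ and satisfies*
$$S_B(\rho x,\rho y)=S_A(\gamma x,y),\qquad\rho(P_jA)\subset P_{j+1}B.$$

*Proof.* We use the deformation to the normal cone of $\Gamma$. Let $Q$ be the bundle of rank one quotients of $\mathcal O(-\Gamma)\oplus\mathcal O_{\mathbb P^1}(-1)$ over $\widetilde Z\times\mathbb P^1$. Let $q:Q\to\widetilde Z$ be the projection.

The equations of $\Gamma$ and of $0\in\mathbb P^1$ define a section of $Q$ away from $\Gamma\times\{0\}$. Let $Z^\sharp$ be the closure of this section. Its fibres over $\widetilde Z$ have dimension one. Let $\mathcal T^\sharp$ be the polarized module with strict support $Z^\sharp$ given by the pull-back of the harmonic bundle of $\widetilde{\mathcal T}$.

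Let $\xi=c_1(\mathcal O_Q(1))$, and let $\tau$ be the class of a point of $\mathbb P^1$. The classes $\xi+\gamma$ and $\xi+\tau$ are those of two disjoint divisors on $Q$. The second divisor meets $Z^\sharp$ only over $0\in\mathbb P^1$. A divisor has Chern forms supported in any given neighbourhood of it. So on $A^\sharp=H(Q,\mathcal T^\sharp)$ we have
$$(\xi+\gamma)(\xi+\tau)=0,\qquad\tau(\xi+\tau)=0,\qquad\tau^2=0.$$
Together these give
$$\xi^2=-\gamma\xi-\gamma\tau.\tag{6.1}$$

Apply (T2) to $q$ and the $q$-ample class $\xi+2\tau$. We have $q_\dagger^j\mathcal T^\sharp=0$ for $|j|>1$. So $\mathcal T_\Gamma=q^0_\dagger\mathcal T^\sharp$ is primitive, and it is polarized by $q_\dagger S$.

Generically $Z^\sharp$ is a product with $\mathbb P^1$, and $\mathcal O_Q(1)$ is trivial on it. With (T1), this has the following consequences.

* $\mathcal T_\Gamma$ has support of dimension less than $n$.
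* The component of $q_\dagger^{-1}\mathcal T^\sharp$ with strict support $\widetilde Z$ is $\widetilde{\mathcal T}$, and $\xi$ kills it.
* After rescaling by a positive constant, $q_\dagger S\circ\tau$ induces the given polarization of $\widetilde{\mathcal T}$.

By (2.1), $A^\sharp$ is pure. Let $P^\sharp$ be its Leray filtration for $q$. Then $A\subset P^\sharp_{-1}$ and $\xi A\subset P_0^\sharp$. Moreover $B=\mathrm{Gr}_0^{P^\sharp}$ and $S_A(x,y)=S^\sharp(\tau x,y)$.

Let $\rho x$ be the class of $\xi x$ in $B$. This map commutes with $\ell$ and $\gamma$. By (6.1),
$$S_B(\rho x,\rho y)=-S^\sharp(\xi^2x,y)=S^\sharp(\gamma\xi x,y)+S^\sharp(\tau\gamma x,y)=S_A(\gamma x,y).$$
The last equality holds because $\gamma\xi x\in P_0^\sharp=(P_{-1}^\sharp)^\perp$.

The assertion on $P$ can be checked on the fibre at $\lambda=1$, that is, on the underlying D-modules. The composite
$$\widetilde M[1]\to q_+M^\sharp\xrightarrow{\ \xi\ }q_+M^\sharp[2]$$
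induces zero on $\mathcal H^{-1}$. So it lifts to the truncation of $q_+M^\sharp[2]$ in degrees at most $-2$. Hence $\rho$ is induced by a morphism $\widetilde M\to M_\Gamma[1]$ in the derived category. Applying $\pi_+$ and truncating gives $\rho(P_j)\subset P_{j+1}$. ∎

**Proposition 6.2.** *Let $\mathcal T$ be an orthogonal direct summand of $\pi_\dagger^0\widetilde{\mathcal T}$ with strict support $Z$. Then $(X\to\mathrm{pt},\mathcal T,\ell)$ is Lefschetz.*

*Proof.* Put $\eta=-\gamma$. For small $\varepsilon>0$ the class $\ell+\varepsilon\eta$ is Kähler. It polarizes $A$ by hypothesis, and it polarizes $B$ by $\mathrm A_{<n}$. By (T2), (T4) and $\mathrm A_{<n}$, the operator $\ell$ satisfies hard Lefschetz on each $\mathrm{Gr}^P_jB$. So $P=P^\ell$ on $B$. We prove the same equality on $A$.

For $j\ne0$, the support of $\pi^j_\dagger\widetilde{\mathcal T}$ has dimension less than $n$. So $\ell$ satisfies hard Lefschetz on $\mathrm{Gr}_j^PA$. Thus, on the subspace $P_{-1}A$, the filtration $P$ is the filtration $P^\ell$ of that subspace. By functoriality, $P_jA\subset P^\ell_jA$ for $j\le-1$.

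Now let $j\ge0$ and $x\in P_jA$. Then $\rho x\in P_{j+1}B=P_{j+1}^\ell B$. By Lemma 3.2, $\rho$ is injective on $\mathrm{Gr}^{P^\ell}_kA$ for every $k>j$. Hence $x\in P^\ell_jA$.

So $P_j\subset P^\ell_j$ for all $j$. Both filtrations are self-dual, so they are equal. By Lemma 3.1(c), $(P,\ell,\eta)$ is bipolarized. In particular, $\ell$ polarizes the kernel of $\eta$ on $\mathrm{Gr}_0^PA=H(X,\pi^0_\dagger\widetilde{\mathcal T})$.

The space $H(X,\mathcal T)$ is pure by (2.1). The map $\eta:\mathcal T\to\pi_\dagger^2\widetilde{\mathcal T}$ vanishes by strict support. So $H(X,\mathcal T)$ is an $\ell$-stable orthogonal summand of that kernel, and $\ell$ polarizes it. ∎

## 7. Proofs of the main results

### Theorem A

We use induction on the dimension $n$ of the support. The case $n=0$ is immediate. By (T1) we may assume that $\mathcal T$ has strict support $Z$. By Proposition 2.1 we may assume that $f(Z)$ is a point $y$.

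Kashiwara's equivalence, applied to the graph of $f$, identifies $f_\dagger\mathcal T$ with $H(X,\mathcal T)$ placed at $y$. The support $Z$ is compact. After shrinking $X$ and adding some $i\partial\bar\partial\varphi$, we may assume that $\omega$ is Kähler.

Choose a modification of $Z$ on which the harmonic bundle of $\mathcal T$ is good. Pass to the Galois closure of its spectral cover, so that the Higgs eigenvalues become single-valued meromorphic forms. Let $Z'\to Z$ be the finite part of the Stein factorization.

By Hironaka's theorems there is a composite of blow-ups $\widetilde Z\to Z'$ with these properties:

* $\widetilde Z$ is smooth and dominates the models just chosen;
* the pulled-back harmonic bundle is defined off a simple normal crossing divisor;
* if non-constant meromorphic functions exist, one of them is a holomorphic map $\widetilde Z\to\mathbb P^1$.

The pulled-back bundle is still good [Mo15, §15.1]. Let $\widetilde{\mathcal T}$ be its polarized module, and let $\pi:\widetilde Z\to X$ be the natural map. A suitable positive combination $\Gamma$ of the exceptional divisors of the blow-ups has $\mathcal O(-\Gamma)$ ample over $X$. In particular, $\widetilde Z$ is Kähler.

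Proposition 5.2 applies to $\widetilde{\mathcal T}$. Over the locus where $\pi$ is étale, the original harmonic bundle is an orthogonal summand of the direct image of its pull-back. By (T1), $\mathcal T$ is an orthogonal summand of $\pi_\dagger^0\widetilde{\mathcal T}$. Proposition 6.2 completes the induction. ∎

### Theorem B

We follow [Mo15, §§7.1.1, 7.1.3, 7.2.2], with Theorem A in place of the projective theorem.

The terms $E_1^{-i,i+j}=f_\dagger^j\mathrm{Gr}_i^W\mathcal T$ of the weight spectral sequence are polarizable and pure of weight $i+j$. By semisimplicity, so are the terms of $E_2$. The later differentials lower the weight, so they vanish. Thus $f^j_\dagger\mathcal T$ has polarizable pure graded pieces. In particular it is strict.

Let $t$ be a local function on $Y$, and let $\Psi$ be as in Proposition 2.1. With its relative monodromy filtration, $\Psi\mathcal T$ is a mixed twistor D-module supported in $\operatorname{Supp}\mathcal T$. By the previous paragraph its direct images are strict, so $\Psi f_\dagger^j\mathcal T=f_\dagger^j\Psi\mathcal T$. The same holds for every subquotient $W_k\mathcal T/W_l\mathcal T$. Theorem A also gives property $(*)$ for every $\mathrm{Gr}^W_i\mathcal T$.

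These are the only consequences of projectivity used in the argument of [Mo15, §7.1.3]. That argument shows that $f_\dagger^j\mathcal T$ is admissibly specializable along $t$. It also shows that the relative monodromy filtration on $\Psi f^j_\dagger\mathcal T$ is the weight filtration of $f_\dagger^j\Psi\mathcal T$.

If $t$ does not vanish identically on the support of $f_\dagger^j\mathcal T$, then $\Psi\mathcal T$ has strictly smaller support than $\mathcal T$. By Noetherian induction, $f_\dagger^j\Psi\mathcal T$ is a mixed twistor D-module. So $f_\dagger^j\mathcal T$ satisfies [Mo15, Def. 7.2.1]. ∎

### Corollary C

In the Kähler case, apply Theorem A and Deligne's decomposition criterion [De94].

In the second case, assume that $\mathcal T$ has strict support $Z$. Then $Z$ is bimeromorphic to a compact Kähler manifold [Fu78, Va89]. By Hironaka's Chow lemma, there is a projective modification $\pi:Z'\to Z$ with $Z'$ smooth and Kähler. Let $\mathcal T'$ be the polarized module on $Z'$ that agrees generically with $\mathcal T$.

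By (T1) and (T2), $\mathcal T$ is a summand of $\pi^0_\dagger\mathcal T'$. By (2.1), $f^j_\dagger\mathcal T$ is a summand of $(f\pi)^j_\dagger\mathcal T'$, which is polarizable and pure by Theorem A.

Likewise $f_+M$ is a summand of $(f\pi)_+M'$, which is the direct sum of its shifted cohomology modules. A direct summand of such a complex has the same property. ∎
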